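\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\fr}{\operatorname{Frac}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{What determines a complete local ring?}
\author{Claude}
\date{Autonomous unpublished manuscript}

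\begin{abstract}
We prove that a complete, normal, local domain of dimension at least 3 with perfect residue field is determined by its partially ordered set of prime ideals. This holds up to a unique isomorphism in characteristic 0, including mixed characteristic, and up to purely inseparable extensions in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a Noetherian ring $R$, the topological space $|\spec R|$ carries the same information as the partially ordered set of prime ideals. Koll\'ar \cite{kol}, building on work of Lieblich and Olsson, proved that in characteristic 0 a normal, projective variety of dimension $\geq 4$ can be recovered from its topological space. Over uncountable fields of characteristic 0, dimension $\geq 2$ is enough \cite{klos}. Castle and O'Gorman \cite{cog} treat quasi-projective varieties over uncountable, algebraically closed fields of any characteristic.

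These results are global, and they need a base field. Here we consider the corresponding questions for a singularity, that is, for a complete local ring $R$.
\begin{itemize}
\item Does $|\spec R|$ determine $R$?
\item Does it at least distinguish $\z_p[[x,y]]$ from $\f_p[[t,x,y]]$?
\end{itemize}

There are several reasons for caution.
\begin{itemize}
\item The spectrum of a 2-dimensional local domain depends only on its cardinality. Thus $\z_p[[x]]$, $\f_q[[t,x]]$ and ${\mathbb C}[[t,x]]$ have homeomorphic spectra.
\item The inclusion $k[[x^2,x^3,y,z]]\subset k[[x,y,z]]$ induces a homeomorphism, and so does $k[[x^p,y,z]]\subset k[[x,y,z]]$ in characteristic $p$.
\item If $\dim R=3$ then the punctured spectrum of $R$ is a surface. Surfaces over finite fields, and arithmetic surfaces, can have very flexible topologies \cite{wk, wie}. For instance, the topology of ${\mathbb P}^2_{\f_p}$, which is the exceptional divisor of the blow-up of $\spec \f_p[[x,y,z]]$, does not depend on $p$.
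\end{itemize}

It turns out that only the first two of these cause trouble.

\begin{thm}\label{main.thm}
Let $R,S$ be complete, normal, Noetherian local domains of dimension $\geq 3$ with perfect residue fields, and let $\Phi:|\spec R|\to|\spec S|$ be a homeomorphism. Then $R$ and $S$ have the same characteristic.
\begin{enumerate}
\item In characteristic 0, whatever the residue characteristic, $\Phi$ is induced by a unique ring isomorphism $S\cong R$.
\item In characteristic $p>0$, $\Phi$ is induced by a finite, purely inseparable homomorphism $S\to R$. Any two homomorphisms $S\to R$ that induce $\Phi$ differ by a power of the Frobenius.
\end{enumerate}
\end{thm}

Conversely, all these homomorphisms induce homeomorphisms, so (\ref{main.thm}) describes every homeomorphism. It has content even for power series rings. If $k$ is perfect then $|\spec k[[x,y,z]]|$ determines $k$. The spectra of $\z_p[[x,y]]$ and $\f_p[[t,x,y]]$ are not homeomorphic, and the automorphisms of the first are exactly the ring automorphisms of $\z_p[[x,y]]$. Artin approximation \cite[2.6]{artin} gives the following consequence.

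\begin{cor}
Let $X_1,X_2$ be normal schemes, flat and of finite type over $\z$, and let $x_i\in X_i$ be closed points of codimension $\geq 3$. The spectra of the completed local rings at the $x_i$ are homeomorphic iff $(X_1,x_1)$ and $(X_2,x_2)$ have a common \'etale neighborhood with the same residue field. \qed
\end{cor}

Theorem \ref{main.thm} concerns formal subvarieties, on which a homeomorphism of varieties does not act in any evident way. Thus it does not imply the global theorems above, and it does not settle \cite[Conj.3]{kol}. Completeness is essential for the proof.

\begin{say}[Terminology and notation]\label{notation}
Complete local rings are Noetherian and carry the adic topology.

A {\it point} of a complete local ring $(A,\fm)$ is a prime $x$ such that $\dim A/x=1$. Let $v_x$ be the valuation of $\fr(A/x)$, normalized by $\min v_x(\fm)=1$.

A point $x'$ is {\it close to} $x$ if $\min v_{x'}(x)$ is large. No point is very close to two given distinct points, since their sum is $\fm$-primary. If $V(I)=\{\fm,x_1,\dots,x_r\}$ and $\min v_{x'}(I)$ is large, then $x'$ is close to one of the $x_j$, since $I$ contains a power of $x_1\cdots x_r$.

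In Sections \ref{count.sec}--\ref{glue.sec}, $(R,\fm)$, $(S,\fn)$ and $\Phi$ are as in (\ref{main.thm}), and $n=\dim R=\dim S$. For $0\neq f\in\fm$ we set $D_f:=\Phi(V(f))$. This is a reduced Weil divisor on $\spec S$, and $J_f\subset S$ denotes its ideal.
\end{say}

\medskip
{\bf Introduction to Sections~\ref{count.sec}--\ref{pencil.sec}}
\medskip

The linkage method of \cite{kol} compares two sections on the intersection of two subvarieties, modulo global units. A local ring has too many units for this to work in the same way. Instead we use the fact that the topology sees how many irreducible components an intersection has.

Counting components shows that $f\mapsto J_f$ is semicontinuous (\ref{semicont.prop}). By Baire's theorem it is then continuous at most $f$. This plays the role that the uncountability of the base field has in \cite{klos, cog}. It follows that the $\Phi$-images of the hypersurfaces near $V(f)$ are, locally, graphs of non-archimedean analytic functions (\ref{chart.prop}).

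Disjoint analytic graphs are almost parallel by the Schwarz lemma, just as for holomorphic motions \cite{mss}. Comparing two parallel families with a pencil, as in the classical coordinatization of a web, we find a ring homomorphism at each point (\ref{point.thm}). It is the derivative of $\Phi$ in the direction normal to $V(f)$.

\medskip
{\bf Introduction to Sections~\ref{hyp.sec}--\ref{anc.sec}}
\medskip

Next we show that these derivatives are the values of regular functions on the normalization of $D_f$. Thus $\Phi$ is algebraic on most hypersurfaces (\ref{hyp.thm}). Newton interpolation over infinitely many hypersurfaces then gives the homomorphism $S\to R$. Symbolically:
$$
\mbox{topology}\stackrel{(\ref{chart.prop})}{\longrightarrow}
\mbox{analytic graphs}\stackrel{(\ref{point.thm})}{\longrightarrow}
\mbox{points}\stackrel{(\ref{hyp.thm})}{\longrightarrow}
\mbox{hypersurfaces}\stackrel{(\ref{end.pf})}{\longrightarrow}
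\mbox{ring}.
$$
Section \ref{anc.sec} contains the facts about complete local rings that we use. It is independent of the other sections.

\section{Conjectures}

The proof suggests two extensions that we are not able to establish. The first needs a version of (\ref{insep.lem}) for imperfect residue fields.

\begin{conj}
With arbitrary residue fields, every homeomorphism as in (\ref{main.thm}) is induced by an isomorphism of the rings in characteristic 0, and of their perfections in characteristic $p$.
\end{conj}

Section \ref{pencil.sec} takes place on a polydisc, but the other steps rely on (\ref{chev.lem}), which fails for affinoid algebras.

\begin{conj}
The same conclusion holds for normal affinoid domains of dimension $\geq 2$ over complete, discretely valued fields.
\end{conj}

\section{Counting intersection points}\label{count.sec}

\begin{prop}\label{semicont.prop}
Let $f_i\to f$ be a convergent sequence in $\fm\setminus\{0\}$ and $s_i\in J_{f_i}$. Then $s_i\to 0$ in $S/J_f$.
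\end{prop}

Proof. By the Artin--Rees lemma it is enough to prove that $s_i\to 0$ in $S/\fp$ for every minimal prime $\fp$ of $J_f$. If this fails then, after passing to a subsequence, $s_i\notin \fp+\fn^N$ for a fixed $N$ and every $i$. We construct a 2-dimensional subset that meets $D_f$ in many points but $D_{f_i}$ in few.

Fix a non-principal ultrafilter on the indices; `most $i$' refers to it. Let $Z$ be the closure of the set of those points $y$ for which $s_i\to 0$ in $S/y$ along the ultrafilter. By (\ref{chev.lem}), $Z$ does not contain $V(\fp)$. Choose $0\neq h\in\fp$ such that $\dim (Z\cap V(h))\leq n-2$. Then choose $l_1,\dots,l_{n-2}\in\fn$ such that
\begin{enumerate}
\item $V(h,l_1,\dots,l_{n-2})$ has dimension 1 and contains no point of $Z$, and
\item $D_f\cap V(l_1,\dots,l_{n-3})$ has dimension 2.
\end{enumerate}
At the finitely many points in (1), the $v_y(s_i)$ are bounded for most $i$. So there is an $M$ such that
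$$
(h,l_1,\dots,l_{n-2},s_i)\supset\fn^M\qtq{for most} i.
\eqno{(\ref{semicont.prop}.3)}
$$
Take $r>\len (S/\fn^M)$ distinct points $y_1,\dots,y_r$ of $V(\fp,l_1,\dots,l_{n-3})$. By prime avoidance there is an $a\in\fn^{M+1}\cap y_1\cap\dots\cap y_r$ such that $h+a$ does not vanish on any 2-dimensional component of the set in (2). Put
$$
W:=V(h+a,l_1,\dots,l_{n-3}).
$$
By Nakayama's lemma, (\ref{semicont.prop}.3) also holds with $h+a$ in place of $h$. Hence $W$ has pure dimension 2, and $W\cap V(s_i)$ has dimension 1 for most $i$. The number of points of $W\cap V(s_i)$ is at most its multiplicity with respect to the parameter $l_{n-2}$, which is at most $\len(S/\fn^M)$. So $W\cap D_{f_i}$ has fewer than $r$ points for most $i$.

On the other hand, $\Phi^{-1}(W)$ has pure dimension 2. No component of it lies in $V(f)$, and it meets $V(f)$ in at least $r$ points. By (\ref{zeros.lem}), it meets $V(f_i)$ in at least $r$ points for $i\gg 1$. This is a contradiction. \qed

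\begin{defn}\label{general.defn}
We call $0\neq f\in\fm$ {\it general} if the following hold.
\begin{enumerate}
\item For every $N$ we have $J_g+\fn^N=J_f+\fn^N$ for all $g$ near $f$.
\item $S$ is regular at every height 2 prime containing $J_f$.
\item If $S$ has mixed characteristic $(0,p)$, then no component of $D_f$ lies in $V(p)$.
\end{enumerate}
\end{defn}

\begin{cor}\label{general.cor}
The general elements form a dense $G_\delta$ subset of $\fm$.
\end{cor}

Proof. Conditions (\ref{general.defn}.2--3) say that $f$ avoids finitely many non-maximal primes, so they are open and dense. Fix $N$. By (\ref{semicont.prop}), $J_g+\fn^N\subset J_f+\fn^N$ for $g$ near $f$. Thus the colength of $J_f+\fn^N$ is a lower semicontinuous function of $f$ that takes finitely many values. So it is locally constant on a dense, open set, and there the inclusion is an equality. Now apply Baire's theorem. \qed

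\section{Nearby hypersurfaces are graphs}\label{chart.sec}

\begin{say}[Equations and good points]\label{data.say}
Let $f$ be general. We do not know that $D_f$ is Cartier, so we choose approximate equations for it.

Take a finite set of primes containing $J_f$ at which $S$ is regular, including the minimal primes of $J_f$. Choose $s\in J_f$ that generates $J_f$ at each of them. In mixed characteristic we also arrange that $s$ lies in no minimal prime of $p$. There is an $e\in S$ outside the chosen primes such that $eJ_f\subset (s)$. By (\ref{general.defn}.1) we can choose
$$
s_g\in J_g\qtq{such that} s_f=s\qtq{and} s_g\to s \mbox{ as } g\to f.
$$
Apply (\ref{noether.say}) to $S/\sqrt{(s)}$ and lift the result to $S$. We get subrings
$$
B_0=O'[[\zeta_1,\dots,\zeta_{n-2}]]\subset B=B_0[[s]]\subset S
$$
such that $S$ is finite over $B$, and \'etale over it at the generic points of $D_f$. We refer to all these choices as a {\it system of equations} for $f$.

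A prime of $D_f$ is {\it good} if it does not contain the uniformizer of $O'$ and $S$ is \'etale over $B$ there. The good primes form a dense, open subset of $D_f$.
\end{say}

\begin{defn}[Charts]\label{chart.defn}
Let $V$ be an analytic neighborhood of a point of $\spec S$ as in (\ref{analytic.say}), with coordinates $(\sigma,\zeta)$ where $\zeta=(\zeta_1,\dots,\zeta_{n-2})$. We call $V$ a {\it chart} for $f$ if there is an $N$ with the following property. For every $g\in f+\fm^N$ there is an analytic function $\gamma_g(\zeta)$, whose graph lies in $V$, such that
$$
J_g\cdot\o(V)=(\sigma-\gamma_g),
$$
and $g\mapsto\gamma_g$ is continuous for the supremum norm.

Note that $V$ is then a chart for every element of $f+\fm^N$. If $P$ is on the graph of $\gamma_g$, then some element of $J_g$ has nonzero differential at $P$. So $D_g$ is regular at $y(P)$, and this element generates $J_g$ there.

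For any system of equations for $f$ we can write $s_g=u_g(\sigma-\gamma_g)$. Since the supremum norm is multiplicative, $u_g\to u_f$ as $g\to f$.
\end{defn}

\begin{prop}\label{chart.prop}
Let $f$ be general, and fix a system of equations for it.
\begin{enumerate}
\item Every good point has a chart for $f$ in which $u_g$ is a unit for $g$ near $f$.
\item There are an integer $K$ and, for $g$ near $f$, elements $c_g\in S$ such that $c_gJ_g\subset (s_g)$ and $c_g\to e^K$ as $g\to f$.
\end{enumerate}
\end{prop}

Proof. For $g$ near $f$, the ring $S/(s_g)$ is generated over $B_0$ by a bounded number $K$ of elements. Write $\operatorname{div}(s_g)=D_g+E_g$. Both summands are effective and have degree $\leq K$ over $B_0$, so the polynomials of (\ref{charpoly.say}) are defined for them.

Let $y$ be a good point and $V$ an analytic neighborhood of it with $\sigma=s$. For $g$ near $f$, Weierstrass preparation gives $s_g=u_g(\sigma-\gamma_g)$ with $|u_g|=1$ on $V$. We need to show that this graph belongs to $D_g$ and not to $E_g$.

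\medskip
{\it Claim \ref{chart.prop}.3.} For $g$ near $f$ there is a $P\in V$ such that $y(P)\in D_g$.
\medskip

Proof. Let $y=y_1,\dots,y_r$ be the points of $V(s)$ over $\xi:=y\cap B_0$. As $g\to f$, every point of $V(s_g)$ over $\xi$ gets close to one of the $y_j$ (\ref{notation}). Assume that the claim fails along a sequence $g\to f$. Then the points of $D_g$ over $\xi$ get close to $y_2,\dots,y_r$ only.

Choose $\theta\in (y_2\cap\dots\cap y_r)\setminus y$. The roots of $Q_{D_g,\theta}$ over $\xi$ tend to 0, while $\theta(y)\neq 0$. So the value of $Q_{D_g,\theta}(\theta)\in J_g$ at $y$ stays away from 0. This contradicts (\ref{semicont.prop}). \qed
\medskip

At such a $P$ the differential of $s_g$ is nonzero, so $s_g$ generates $J_g$ at $y(P)$. Hence every element of $J_g$ vanishes on the graph near $P$, and so on the whole graph. Thus $J_g\cdot\o(V)=(\sigma-\gamma_g)$ for all $g$ in some ball $f+\fm^N$, and $E_g$ contains none of the points $y(P)$ with $P\in V$.

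If $g_i\to g$ in this ball, then $s_{g_i}\to 0$ in $S/J_g$ by (\ref{semicont.prop}). So $s_{g_i}\to 0$ uniformly on the graph of $\gamma_g$, that is, $\gamma_{g_i}\to\gamma_g$. This proves (1).

Next let $\xi$ be a point of $B_0$ such that all points of $D_f$ over $\xi$ are good. These $\xi$ are dense in $\spec B_0$. By the above, as $g\to f$, the points of $E_g$ over $\xi$ get close to points of $V(s)\setminus D_f$, and $e$ vanishes at those. So the non-leading coefficients of $Q_{E_g,e}$ tend to 0 at $\xi$. By (\ref{chev.lem}) they tend to 0 in $B_0$. Therefore
$$
c_g:=e^{K-\deg E_g}\,Q_{E_g,e}(e)
$$
tends to $e^K$. It vanishes along the divisor $E_g$, so $c_gJ_g\subset(s_g)$ since $S$ is normal. \qed

\section{Pencils and residue fields}\label{pencil.sec}

\begin{say}\label{G.say}
Fix a chart $V$ and write ${\mathcal B}=f+\fm^N$ for its ball. For $P\in V$ set $x(P):=\Phi^{-1}(y(P))$. For $g\in{\mathcal B}$ and $a\in\fm^N$ set
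$$
x_g(\zeta):=x\bigl(\gamma_g(\zeta),\zeta\bigr)\qtq{and} G_g(a):=\gamma_{g-a}-\gamma_g.
$$
Since $g\in x(\sigma,\zeta)$ iff $\sigma=\gamma_g(\zeta)$, we have
$$
G_g(a)(\zeta)=0\ \Leftrightarrow\ a\in x_g(\zeta).
\eqno{(\ref{G.say}.1)}
$$
This, and the continuity of $g\mapsto \gamma_g$, is all that we use about $\Phi$ in this section.
\end{say}

\begin{thm}\label{point.thm}
Let $P=(\sigma_P,\zeta_P)\in V$ and assume that $x:=x(P)$ meets ${\mathcal B}$.
\begin{enumerate}
\item There is a ring homomorphism $\chi_P:R\to\Omega$ with kernel $x$ such that
$$
\chi_P(u)=\lim_{i\to\infty}\frac{G_g(ut^i)(\zeta_P)}{G_g(t^i)(\zeta_P)}
\qtq{for all} g\in{\mathcal B}\cap x,\ t\in\fm\setminus x,\ u\in R.
$$
\item If $g\in{\mathcal B}\cap x$, $a\in\fm^N\cap x$ and $u\notin x$, then $G_g(a)$ and $G_g(ua)$ vanish to the same order at $\zeta_P$ along every line.
\end{enumerate}
\end{thm}

We may assume that $P=(0,0)$. Until the last paragraph of the proof we restrict everything to a fixed line through $0$, with coordinate $\zeta$. We write $\ord$ for the order of vanishing at $0$, and put $\alpha_g(a):=G_g(a)(0)$. The letters $g,h$ denote elements of ${\mathcal B}\cap x$, and $t$ denotes an element of $\fm\setminus x$. We write $A_i\sim B_i$ if $A_i/B_i\to 1$.

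\begin{say}[Parallel families]\label{parallel.say}
Let $u\notin x$. Then $\alpha_g(ut^N)\neq 0$, so by (\ref{G.say}.1) we have $ut\notin x_g(\zeta)$ on some disc around 0. None of the $G_g(ut^i)$, $i\geq N$, has a zero on this disc. So (\ref{analytic.say}.4) gives
$$
G_g(ut^i)(\zeta_i)\sim\alpha_g(ut^i)\qtq{whenever}\zeta_i\to 0.
\eqno{(\ref{parallel.say}.1)}
$$

{\it Claim \ref{parallel.say}.2.} Assume that $\gamma_g\neq\gamma_h$. Let $w\in\fm^N\setminus x$, $j\in\{1,2\}$ and $g':=g-wh^j$. Let $u\notin x$ and $b_i:=ut^i$. Then $\gamma_{g'}$ differs from both $\gamma_g$ and $\gamma_h$, and there are $0\neq\zeta_i\to 0$ such that
$$
\alpha_h(b_i)\sim(\gamma_{g'}-\gamma_h)(\zeta_i)\qtq{and}
\alpha_g(wb_i^j)\sim(\gamma_{g'}-\gamma_g)(\zeta_i).
$$

Proof. For small $\zeta$ we have $w\notin x_{g'}(\zeta)$. So if $x_{g'}(\zeta)$ contains one of $g,h$, then it contains both. This does not happen for small $\zeta\neq 0$, which proves the first assertion.

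The functions $\gamma_{h-b_i}-\gamma_{g'}$ converge to $\gamma_h-\gamma_{g'}$, which vanishes at 0. By (\ref{analytic.say}.5) they have zeros $\zeta_i\to 0$. The prime $x_{g'}(\zeta_i)$ contains $g'$ and $h-b_i$, hence also $g-wb_i^j$. Thus
$$
\gamma_{g'}(\zeta_i)=\gamma_{h-b_i}(\zeta_i)=\gamma_{g-wb_i^j}(\zeta_i),
$$
and we conclude by (\ref{parallel.say}.1). Finally, $\zeta_i\neq 0$ since $b_i\notin x$. \qed
\end{say}

The next step is to show that the members of a pencil all have the same order of contact with each other. This order need not be 1 in characteristic $p$. The case $j=2$ of (\ref{parallel.say}.2) is needed only here.

\begin{lem}\label{order.lem}
Assume that $\mu:=\ord(\gamma_g-\gamma_h)$ is finite, and set $g_w:=g-wh$. Then
$$
\ord(\gamma_{g_w}-\gamma_g)=\ord(\gamma_{g_w}-\gamma_h)\qtq{for all} w\in\fm^N\setminus x.
$$
If $w$ is small, then both are equal to $\mu$.
\end{lem}

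Proof. With the notation of (\ref{parallel.say}.2), set
$$
\rho_j(w):=\frac{\ord(\gamma_{g'}-\gamma_g)}{\ord(\gamma_{g'}-\gamma_h)}
=\lim_{i\to\infty}\frac{\log|\alpha_g(wb_i^j)|}{\log|\alpha_h(b_i)|}.
$$
This is a positive number that does not depend on $u$ or $t$.

Take $u=1$ and $t=w$, and put $A_i:=\log|\alpha_g(w^i)|$ and $B_i:=\log|\alpha_h(w^i)|$. Then
$$
A_{i+1}/B_i\to\rho_1(w),\quad A_{i+2}/B_i\to\rho_1(w^2),\quad A_{2i+1}/B_i\to\rho_2(w).
$$
So both $B_{i+1}/B_i$ and $B_{2i}/B_i$ have finite, positive limits. This forces $B_{i+1}/B_i\to 1$. For any other $w'\in\fm^N\setminus x$ we get that
$$
\rho_1(ww')=\lim\frac{\log|\alpha_g(w'w^{i+1})|}{B_{i+1}}\cdot\frac{B_{i+1}}{B_i}=\rho_1(w').
$$
By symmetry $\rho_1(w)=\rho_1(w')$. So $\rho_1$ is a constant $\rho$, and $A_i/B_i\to\rho$.

If $\gamma_{g_w}(\zeta)=\gamma_h(\zeta)$, then $x_h(\zeta)$ contains $g$, so $\gamma_g(\zeta)=\gamma_h(\zeta)$. Hence, on a disc that does not depend on $w$, the only zero of $\gamma_{g_w}-\gamma_h$ is $0$. Letting $w\to 0$, we see from (\ref{analytic.say}.5) that its order is $\mu$ for small $w$. Then $\ord(\gamma_{g_w}-\gamma_g)\geq\mu$, and so $\rho\geq 1$.

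Interchanging $g$ and $h$ shows that $\lim B_i/A_i\geq 1$ as well. Thus $\rho=1$. \qed

\begin{lem}\label{multiple.lem}
Let $a\in\fm^N\cap x$ and assume that $G_g(a)\neq 0$. Then $\ord G_g(ua)=\ord G_g(a)$ if $u\notin x$, and $\ord G_g(ua)>\ord G_g(a)$ if $u\in x$.
\end{lem}

Proof. Apply (\ref{order.lem}) to $h:=g-a$. We have
$$
g-wh=(1-w)(g-w'a)\qtq{where} w'=-w/(1-w),
$$
and multiplying by a unit does not change the graph. So $\ord G_g(w'a)=\ord G_g(a)$ for all small $w'\notin x$. If $u\notin x$, then $G_g(ua)\neq 0$ by (\ref{G.say}.1) and (\ref{parallel.say}). Using the previous equality for both $a$ and $ua$, we get
$$
\ord G_g(ua)=\ord G_g(w'ua)=\ord G_g(a).
$$

Now let $u\in x$. If $G_g(t^Nu)=0$, then $u\in x_g(\zeta)$ for all small $\zeta$, so $G_g(ua)=0$. Otherwise, by (\ref{analytic.say}.5), the $G_g\bigl(t^N(u+t^i)\bigr)$ have zeros $\zeta_i\to 0$. These $\zeta_i$ are nonzero, and $u+t^i\in x_g(\zeta_i)$ for $i\gg 1$. Thus $G_g\bigl((u+t^i)a\bigr)$ vanishes to order $\ord G_g(a)$ at 0, and it has a further zero at $\zeta_i$. So its limit $G_g(ua)$ has a larger order at 0. \qed

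\begin{say}[Proof of (\ref{point.thm})]\label{point.pf}
Part (2) follows from (\ref{multiple.lem}), since $G_g(a)=0$ implies that $G_g(ua)=0$.

For (1), let $g,h,\mu,g_w$ be as in (\ref{order.lem}), now with $w\in\fm^N$ arbitrary. By (\ref{multiple.lem}),
$$
\ord(\gamma_{g_w}-\gamma_g)=\ord G_g(wh)=\ord G_g(t^Mwh)\qtq{for every} M.
$$
This equals $\mu$ if $w\notin x$, by (\ref{order.lem}). It exceeds $\mu$ if $w\in x$, by (\ref{multiple.lem}). In both cases $\ord(\gamma_{g_w}-\gamma_h)=\mu$. So we can write
$$
\gamma_{g_w}-\gamma_h=\tau(w)^{-1}\zeta^\mu+(\mbox{higher order terms}),\qquad \tau(w)\in\Omega^\times.
$$
The same arguments apply with $g_w$ in place of $g$. They show that, for $d\in\fm^N$, we have $\tau(w+d)=\tau(w)$ iff $d\in x$.

For $d\in\fm^N\setminus x$ and $u\notin x$, apply (\ref{parallel.say}.2) to the pair $g_w,h$, with $g'=g_{w+d}$. We get that
$$
\frac{\alpha_{g_w}(dut^i)}{\alpha_h(ut^i)}\longrightarrow
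\frac{\tau(w)-\tau(w+d)}{\tau(w)}.
\eqno{(\ref{point.pf}.1)}
$$
Replacing $(d,u)$ by $(ud,1)$ does not change the numerator on the left. Dividing the two formulas, we obtain
$$
\chi(u):=\lim_{i\to\infty}\frac{\alpha_h(ut^i)}{\alpha_h(t^i)}=\frac{\tau(w+ud)-\tau(w)}{\tau(w+d)-\tau(w)}.
\eqno{(\ref{point.pf}.2)}
$$
This also holds for $u\in x$, where both sides are 0. The limit does not involve $w$ or $d$, and the right side does not involve $t$. So $\chi$ depends on none of them, and $\chi(u)=0$ iff $u\in x$.

Using (\ref{point.pf}.2) with $d$ and with $vd$ shows that $\chi(uv)=\chi(u)\chi(v)$. Next let $a\notin x$. Taking $w=0$ gives
$$
\tau(ud)=\tau(0)+\chi(u)\bigl(\tau(d)-\tau(0)\bigr).
$$
Taking $w=ad$, and $-d$ in place of $d$, gives
$$
\frac{\chi(b)}{\chi(a)}=\frac{\tau(ad-bd)-\tau(ad)}{\tau(0)-\tau(ad)}=\frac{\chi(a)-\chi(a-b)}{\chi(a)}.
$$
Thus $\chi(u+v)=\chi(u)+\chi(v)$ whenever $u+v\notin x$. If $u+v\in x$, choose $c$ such that $c,v+c\notin x$, and compute $\chi(u+v+c)$ in two ways. So $\chi$ is a ring homomorphism.

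The limit in (\ref{point.pf}.1) is nonzero and independent of $u$. Taking $w=0$ and $d=t^N$, we see that $\alpha_g(ut^i)/\alpha_g(t^i)$ also tends to $\chi(u)$.

We now return to the whole polydisc. We have proved that the limit in (\ref{point.thm}.1) exists, is a homomorphism with kernel $x$, and is the same for $g$ and $h$, provided that $\gamma_g\neq\gamma_h$ on some line through 0. It remains to find such an $h$ for any given $g$. Since $n\geq 3$, there is a $\zeta$ such that $x_g(\zeta)\neq x$. Take $h=g-a$ with $a\in(\fm^N\cap x)\setminus x_g(\zeta)$. This $h$ also serves for every other element with the same graph as $g$. \qed
\end{say}

\section{General hypersurfaces}\label{hyp.sec}

\begin{thm}\label{hyp.thm}
Let $f$ be general, $\fp$ a minimal prime of $f$, and $\bar S$ the normalization of $S/\Phi(\fp)$. There is a ring homomorphism $\chi_\fp:R\to\bar S$ with kernel $\fp$ and with the following properties.
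\begin{enumerate}
\item $\chi_\fp(w)(P)=\chi_P(w)$ for every chart $V$ for $f$ and every $P\in V$ such that $\fp\subset x(P)$.
\item $\bar S$ is finite over $R/\fp$, and the extension of fraction fields is purely inseparable.
\item $\Phi\bigl(\chi_\fp^{-1}(\fq)\bigr)=\fq\cap S$ for every height 1 prime $\fq\subset\bar S$.
\end{enumerate}
\end{thm}

Proof. The evaluation in (1) makes sense because $D_f$ is regular at $y(P)$. We call these $P$ the {\it chart points}; they are dense by (\ref{chart.prop}.1). For a height 1 prime $\fq\subset\bar S$ we write $\Lambda(\fq):=\Phi^{-1}(\fq\cap S)$. This is a height 2 prime of $R$ containing $\fp$.

Fix a system of equations for $f$. Call $t\in\fm$ {\it admissible} if $V(f,t)$ has dimension $n-2$ and $\Phi$ maps its generic points to good primes. This only excludes the elements of finitely many non-maximal primes.

Assume first that $w\in R$ lies in no minimal prime of $f$. Choose an admissible $t$ such that $V(f,t)$ and $V(f,w)$ have no common component. For $i\gg 1$ set
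$$
r_i:=s_{f-wt^i}/s_{f-t^i}\in\fr(\bar S).
$$
Let $P$ be a chart point such that $e(P)\neq 0$ and $t\notin x(P)$. Then $s$ generates $J_f$ at $y(P)$, so $u_f(P)\neq 0$. Since $s_{f-a}(P)=-u_{f-a}(P)\,G_f(a)(\zeta_P)$, we get from (\ref{point.thm}.1) that
$$
r_i(P)\to\chi_P(w).
\eqno{(\ref{hyp.thm}.4)}
$$

\medskip
{\it Claim \ref{hyp.thm}.5.} Assume that $\fq\cap S$ is good, $a\in\Lambda(\fq)\setminus\fp$ and $u\notin\Lambda(\fq)$. If $a$ is small enough, then $\ord_\fq s_{f-ua}=\ord_\fq s_{f-a}$. The bound on $a$ depends only on $\fq$.
\medskip

Proof. Take a chart as in (\ref{chart.prop}.1) around a good point of $V(\fq\cap S)$. On the graph of $\gamma_f$, the two functions are unit multiples of $G_f(ua)$ and $G_f(a)$. If their orders at $\fq$ differ, then one of the two quotients is regular and vanishes at a general point of $V(\fq\cap S)$. By (\ref{analytic.say}.3) we can find such a point $P$ in the chart, with $u\notin x(P)$. Restricting to a general line through $P$ contradicts (\ref{point.thm}.2). \qed
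\medskip

We next bound the poles of $r_i$. If $t\in\Lambda(\fq)$, then $\ord_\fq r_i=0$ for $i\gg 1$ by (\ref{hyp.thm}.5). There are only finitely many such $\fq$. If $t\notin\Lambda(\fq)$, then $J_{f-t^i}\not\subset\fq$, so (\ref{chart.prop}.2) gives
$$
\ord_\fq s_{f-t^i}\leq\ord_\fq c_{f-t^i}.
\eqno{(\ref{hyp.thm}.6)}
$$
Thus $c_{f-t^i}\,r_i\in\bar S$ for $i\gg 1$. This sequence converges at a dense set of points by (\ref{hyp.thm}.4), hence in $\bar S$ by (\ref{chev.lem}). Write its limit as $e^K\chi_\fp(w)$.

The rational function $\chi_\fp(w)$ takes the value $\chi_P(w)$ at a dense set of chart points. So it depends neither on $t$ nor on the system of equations. By (\ref{general.defn}.2), we can choose $e$ outside any given $\fq$. Hence $\chi_\fp(w)\in\bar S$. For any given chart point $P$, we can also arrange that $e(P)\neq 0$ and $t\notin x(P)$. So (1) holds for $w$.

Every element of $R$ is the difference of two elements that lie in no minimal prime of $f$. Therefore (1) defines $\chi_\fp$ on all of $R$. By (\ref{point.thm}.1) it is a ring homomorphism with kernel $\fp$, and
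$$
\chi_\fp^{-1}(y)=\Phi^{-1}(y)\qtq{for every good point $y$ containing $\Phi(\fp)$.}
\eqno{(\ref{hyp.thm}.7)}
$$

\medskip
{\it Claim \ref{hyp.thm}.8.} We have $\chi_\fp(\Lambda(\fq))\subset\fq$. Conversely, if $e\notin\fq$ and $w\notin\Lambda(\fq)$ is admissible, then $\chi_\fp(w)\notin\fq$.
\medskip

Proof. The ideal $\Lambda(\fq)$ is generated by elements $w$ that lie in no minimal prime of $f$. For these, $t\notin\Lambda(\fq)$ and $s_{f-wt^i}\in\fq$. So $c_{f-t^i}r_i\in\fq$ by (\ref{hyp.thm}.6). Choosing $e\notin\fq$ and passing to the limit gives $\chi_\fp(w)\in\fq$.

For the converse, consider the finitely many $\fq'$ such that $w\in\Lambda(\fq')$. By (\ref{hyp.thm}.5), $\ord_{\fq'}s_{f-wt^i}$ is independent of $i\gg 1$. Choose $\omega\in\bar S\setminus\fq$ that vanishes to at least these orders. Arguing as before, $\omega\, c_{f-wt^i}\,r_i^{-1}$ lies in $\bar S$ and converges there. Its limit is $\omega e^K/\chi_\fp(w)$. Since $\omega e\notin\fq$, we get $\chi_\fp(w)\notin\fq$. \qed
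\medskip

Choose two systems of equations such that no $\fq$ contains both of their elements $e$. Let $w_1,\dots,w_{n-1}$ be a system of parameters of $R/\fp$ whose members are admissible for both. By (\ref{hyp.thm}.8), the divisor of $\chi_\fp(w_j)$ is nonempty and lies over $D_{w_j}$. So the $\chi_\fp(w_j)$ generate an ideal that is primary to the maximal ideal of $\bar S$. In particular, $\chi_\fp$ is local.

In view of (\ref{hyp.thm}.7), we can apply (\ref{insep.lem}) to get (2). Then $\chi_\fp^{-1}(\fq)$ has height 2 and contains $\Lambda(\fq)$, which proves (3). \qed

\medskip

There are infinitely many such $\fp$, and $\bar S$ has the same characteristic as $S$ by (\ref{general.defn}.3). Hence $R$ and $S$ have the same characteristic. From now on, $q$ denotes a power of $p$ in characteristic $p$, and $q=1$ in characteristic 0.

\section{Gluing the hypersurfaces}\label{glue.sec}

\begin{say}[Choosing coordinates]\label{coord.say}
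By (\ref{noether.say}) there is a finite, generically \'etale extension
$$
A=O[[f,z_1,\dots,z_{n-2}]]\subset R,
$$
and we are free to perturb $f$ and the $z_l$. Let $t$ be the uniformizer of $O$, and let $O_0\subset O$ be the subring $\q[[t]]$, $\f_p[[t]]$ or $\z_p$. We use (\ref{general.cor}) twice.

First choose the $z_l$ such that $z_l-t^j$ is general for every $j\geq 1$. The complete metric space ${\mathcal C}:=(t,z_1)\,O_0[[z_1]]$ has a countable, dense subset containing 0. Next choose $f$ such that $f-c$ is general for every $c$ in this subset. Then $f$ is general, and
\begin{enumerate}
\item $f-c$ is general for all $c$ in a dense $G_\delta$ subset of ${\mathcal C}$.
\end{enumerate}

Fix a system of equations for $f$. The points $(z_l=t^{j_l})$ are dense in $\spec A_0$, where $A_0:=O[[z_1,\dots,z_{n-2}]]$. Replace $z_l$ by a suitable $z_l-t^{j_l}$; this changes neither $A$ nor ${\mathcal C}$. We may thus assume that the $z_l$ are general, and that all points $y_1,\dots,y_r$ of $\Phi\bigl(V(f,z_1,\dots,z_{n-2})\bigr)$ are good. Let $V_1,\dots,V_r$ be charts for $f$ around them.

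\medskip
{\it Claim \ref{coord.say}.2.} For $M\gg 1$ the following holds. Let $x$ be a point that contains $f-a_0$ and all the $z_l-a_l$, where $a_0,\dots,a_{n-2}\in t^MO$. Then $x=x(P)$ for some $P$ in one of the $V_j$.
\medskip

Proof. By (\ref{general.defn}.1), the ideal $J_f+\sum_l J_{z_l}$ is contained in $\Phi(x)+\fn^{M'}$, where $M'\to\infty$ with $M$. So $\Phi(x)$ is close to one of the $y_j$ by (\ref{notation}). Now use (\ref{analytic.say}.1). \qed
\medskip

Fix such an $M$, large enough that each $V_j$ is a chart for every element of $f+\fm^M$. Also fix a basis $\theta_1,\dots,\theta_d\in R$ of $\fr R$ over $\fr A$, with discriminant $0\neq\Delta\in A$. Then $R[1/\Delta]$ is free and \'etale over $A[1/\Delta]$.
\end{say}

\begin{say}[Choosing hypersurfaces]\label{ci.say}
Assume that $f-c$ is general. By (\ref{hyp.thm}.2) there is a $q$ such that, for every minimal prime $\fp$ of $f-c$, the $q$th powers of elements of $S$ lie in the image of the normalization of $R/\fp$. By Baire's theorem and (\ref{coord.say}.1), a single $q$ works for a set of $c$ that is dense in some ball $U\subset (t,z_1)^MO_0[[z_1]]$. Fix this $q$.

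\medskip
{\it Claim \ref{ci.say}.1.} This dense set contains a sequence $c_1,c_2,\dots$ with the following properties, for distinct $i,j,k$.
\begin{enumerate}
\item[(a)] $c_i-c_j$ is a unit times a product of distinct factors $z_1-\beta$, with $\beta\in t^MO$.
\item[(b)] For each such $\beta$, the discriminant $\Delta$ does not vanish identically on $V(f-c_i,z_1-\beta)$.
\item[(c)] $c_i-c_j$ and $c_i-c_k$ have no common factor.
\end{enumerate}
\medskip

Proof. Pick $c_0\in U$ such that $f-c_0$ does not divide $\Delta$. Then $\Delta$ vanishes on $V(f-c_0,z_1-t^m)$ for only finitely many $m$. Inductively choose pairwise disjoint, finite sets $I_i$ of the other integers $m\geq M$, and choose $c_i$ such that $c_i-c_0$ is very close to
$$
p_i:=\textstyle\prod_{m\in I_i}(z_1-t^m).
$$
By making $I_j$ large, we make $c_j-c_0$ as small as we like compared with the earlier choices. So, for $j>i$, $c_i-c_j$ is very close to $p_i$. By Weierstrass preparation and Hensel's lemma, it is a unit times $\prod_{m\in I_i}(z_1-\beta_m)$ with $\beta_m$ very close to $t^m$. Moreover, $c_i(\beta_m)$ is very close to $c_0(t^m)$. This gives (a) and (b).

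A common zero in (c) would be a zero of all three differences. Its valuation would then lie in two of the sets $I_i,I_j,I_k$, which is impossible. \qed
\medskip

By (b), $R/(f-c_i)$ is generically \'etale over $A/(f-c_i)=A_0$. Let $\bar R_i$ be the product of the normalizations of its irreducible components. Define a ring homomorphism
$$
\psi_i:S\to\bar R_i\qtq{by}\chi_\fp\bigl(\psi_i(s)\bigr)=s^q\quad\mbox{for every minimal prime $\fp$ of $f-c_i$.}
$$
Here and below $s$ denotes an arbitrary element of $S$.
\end{say}

\begin{lem}\label{interp.lem}
For $s\in S$ and $\theta\in R$, set $w_i:=\tr_{\bar R_i/A_0}\bigl(\theta\,\psi_i(s)\bigr)\in A_0$. There is a $w\in A$ such that $w\equiv w_i$ modulo $(f-c_i)$ for every $i$.
\end{lem}

Proof. We first show that $c_i-c_j$ divides $w_i-w_j$. Let $z_1-\beta$ be one of its factors, and consider the $O$-points
$$
\xi=\bigl(c_i(\beta),\beta,\beta_2,\dots,\beta_{n-2}\bigr)\in\spec A,\qtq{where}\beta_l\in t^MO \mbox{ and }\Delta(\xi)\neq 0.
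$$
They are dense in $V(f-c_i,z_1-\beta)$ by (\ref{ci.say}.1.b). Over $\xi$, the ring $\bar R_i$ agrees with $R/(f-c_i)$ and is \'etale over $A_0$. So $w_i(\xi)$ is the sum of the traces of the values of $\theta\psi_i(s)$ at the points $x$ over $\xi$. The same holds for $j$.

By (\ref{coord.say}.2), each such $x$ is $x(P)$ for some $P$ in a common chart of $f-c_i$ and $f-c_j$. Extend $\chi_P$ to $\fr(R/x)$. By (\ref{hyp.thm}.1),
$$
\chi_P\bigl(\psi_i(s)(x)\bigr)=s(P)^q=\chi_P\bigl(\psi_j(s)(x)\bigr).
$$
Since $\chi_P$ is injective on $\fr(R/x)$, the two values at $x$ agree. Thus $w_i(\xi)=w_j(\xi)$, and so $z_1-\beta$ divides $w_i-w_j$. The factors of $c_i-c_j$ are distinct, so their product also divides $w_i-w_j$.

Now assume that $W_m\in A_0[f]$ satisfies $W_m(c_i)=w_i$ for $i\leq m$. Then $w_{m+1}-W_m(c_{m+1})$ is divisible by each $c_{m+1}-c_i$. By (\ref{ci.say}.1.c) it is divisible by their product; call the quotient $\lambda_m\in A_0$. Set
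$$
W_{m+1}:=W_m+\lambda_m\textstyle\prod_{i\leq m}(f-c_i).
$$
The $W_m$ converge in $A$, and their limit is the required $w$. \qed

\begin{say}[Proof of (\ref{main.thm}), existence]\label{end.pf}
Apply (\ref{interp.lem}) to $\theta_1,\dots,\theta_d$, and let $\psi(s)\in\Delta^{-1}R$ be the element for which the $\tr(\theta_j\psi(s))$ are the resulting elements of $A$. The trace form is nondegenerate where $\Delta\neq 0$. So $\psi(s)$ restricts to $\psi_i(s)$ on $V(f-c_i)$ for every $i$.

A rational function is determined by its restrictions to infinitely many divisors. Hence $\psi$ is a ring homomorphism. Its image is a ring contained in the finite $R$-module $\Delta^{-1}R$, so it is integral over $R$. Thus we have
$$
\psi:S\to R.
$$
It remains to check that $\psi^{-1}(Q)=\Phi(Q)$ for every prime $Q\subset R$. By (\ref{hyp.thm}.3), this holds if $Q$ has height 2 and contains one of the $f-c_i$.

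Let $Q$ have height 1. It contains at most one of the $f-c_i$. For each of the others, choose a height 2 prime $\Lambda_i\supset Q+(f-c_i)$. By (\ref{ci.say}.1.c), no height 2 prime contains three of the $f-c_i$, so there are infinitely many distinct $\Lambda_i$. Therefore $Q=\bigcap\Lambda_i$ and $\Phi(Q)=\bigcap\Phi(\Lambda_i)$, which gives $\psi^{-1}(Q)=\Phi(Q)$.

Every nonzero prime is the union of the height 1 primes in it, and $(0)$ is the intersection of all height 1 primes. So $\psi$ induces $\Phi$. By (\ref{insep.lem}), $\psi$ is finite and purely inseparable. In characteristic 0 it is an isomorphism, since $S$ is normal. \qed
\end{say}

\begin{say}[Proof of (\ref{main.thm}), uniqueness]
Let $\psi:S\to R$ be any homomorphism that induces $\Phi$. By (\ref{insep.lem}) we can view $S$ as a subring of $R$, with $R^q\subset S$ for some $q$.

Let $f$ be general, $\fp$ a minimal prime of $f$, and $V$ a chart for $f$ around a good point containing $\Phi(\fp)$. The zero set of $g^q\in S$ in $V$ is the graph of $\gamma_g$. So
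$$
g^q=\epsilon_g(\sigma-\gamma_g)^m,
$$
where $\epsilon_g$ is a unit. For $g$ near $f$ the exponent $m$ is constant, and $\epsilon_g\to\epsilon_f$ as $g\to f$. Evaluate this for $g=f-wt^i$ and $g=f-t^i$ at points of the graph of $\gamma_f$, and use (\ref{point.thm}.1). We get that
$$
w^q=\chi_\fp(w)^m\qtq{in $\bar S$, for every} w\in R.
$$
Since both $w\mapsto w^q$ and $\chi_\fp$ are additive, $m$ is a power of $p$, or $m=1$ in characteristic 0. So $\chi_\fp\circ\psi$ is an integral power of the Frobenius, which is the identity in characteristic 0.

The map $\chi_\fp$ depends only on $\Phi$ and $f$, and it is injective on $R/\fp$. So any two choices of $\psi$ differ by a power of the Frobenius modulo $\fp$. By (\ref{general.cor}) there are uncountably many $\fp$. Hence the same power works for infinitely many of them, and thus in $R$. \qed
\end{say}

\section{Complete local rings}\label{anc.sec}

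\begin{lem}\label{chev.lem}
Let $A$ be a reduced, complete local ring and $\Sigma$ a Zariski dense set of points. If a sequence $a_i\in A$ converges (resp.\ converges to 0) in $A/x$ for every $x\in\Sigma$, then it does so in $A$. The same holds for limits along a filter.
\end{lem}

Proof. The intersection of all the $x\in\Sigma$ is 0. By Chevalley's lemma \cite[Lem.7]{chev}, every $\fm^N$ contains a finite intersection $I=x_1\cap\dots\cap x_r$. By the Artin--Rees lemma, the topology of $A/I$ is induced by that of $\prod A/x_j$. \qed

\begin{lem}\label{zeros.lem}
Let $A$ be a 2-dimensional, complete local domain, $f_i\to f\neq 0$ a convergent sequence in $\fm$, and $x$ a point of $V(f)$. For $i\gg 1$ there are points of $V(f_i)$ as close to $x$ as we like.
\end{lem}

Proof. We may assume that $A$ is normal, hence Cohen--Macaulay. If $(f,g)$ is $\fm$-primary, then $(f_i,g)=(f,g)$ for $i\gg 1$, and
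$$
\len A/(f,g)=\len A/(f_i,g)=\textstyle\sum_{x'\in V(f_i)}m_{x'}v_{x'}(g),
$$
where the weights $m_{x'}>0$ do not depend on $g$. Choose $l\in\fm$ such that $(f,l)$ is $\fm$-primary. Taking $g=l$ shows that the total weight is bounded.

Choose $e$ such that $V(e,f)=\{x,\fm\}$, and take $g=e+l^N$ with $N\gg 1$. The left side is at least a fixed positive multiple of $N$. So for $i\gg 1$ there is an $x'\in V(f_i)$ for which $v_{x'}(e+l^N)$, and hence $v_{x'}(e)$, is large. Also $v_{x'}(f)=v_{x'}(f-f_i)$ is large. Thus $x'$ is close to $x$. \qed

\begin{say}[Noether normalization]\label{noether.say}
Let $A$ be a reduced, equidimensional, complete local ring of dimension $d\geq 1$ with perfect residue field $k$. If $A$ does not contain a field, assume that $p$ is not a zero divisor. Then $A$ is finite and generically \'etale over a subring $O[[z_1,\dots,z_{d-1}]]$. Here $O=k[[t]]$ if $A$ contains a field, and otherwise $O=W(k)$ and $t=p$. In characteristic 0 this is Cohen's theorem. In characteristic $p$ it is the Cohen--Gabber theorem; see \cite[7.1]{go} or \cite{ks}.

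If $A$ is a domain, these properties survive small perturbations $z'_l$ of the $z_l$. Only separability in characteristic $p$ needs an argument. The $dz_l$ form a basis of the differentials of $\fr A$ over $\fr O$. The dual derivations $\partial_l$ send $A$ into $\delta^{-1}A$ for some $0\neq \delta\in A$, and they are continuous. So $\det(\partial_lz'_j)\neq 0$ for $z'$ near $z$.
\end{say}

\begin{say}[Characteristic polynomials]\label{charpoly.say}
Let $S$ be a complete, normal local domain and $B_0\subset S$ a regular subring of dimension $\dim S-1$. Let $E=\sum m_jE_j$ be an effective divisor on $\spec S$ that is finite over $B_0$. For $\theta\in S$, let $Q_{E,\theta}\in B_0[T]$ be the product of the $m_j$th powers of the characteristic polynomials of $\theta|_{E_j}$ over $\fr B_0$. It is monic of degree $\deg E$, and $Q_{E,\theta}(\theta)\in S$ vanishes along each $E_j$ to order $\geq m_j$.

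The roots of $Q_{E,\theta}$ over a point $\xi$ of $B_0$ are values of $\theta$ at points of $E$ over $\xi$. To see this, split the polynomial in a finite, normal extension of $B_0$, and reduce modulo a prime over $\xi$.
\end{say}

\begin{say}[Analytic neighborhoods]\label{analytic.say}
Let $O'$ be a complete discrete valuation ring, and $\Omega$ the algebraic closure of its fraction field. Let $S$ be a complete local domain that is finite over $B=O'[[\sigma,\zeta_1,\dots,\zeta_{n-2}]]$. Let $y$ be a point of $S$ that does not contain the uniformizer of $O'$, and at which $S$ is \'etale over $B$.

Choose an $O'$-embedding $S/y\to\Omega$, and let $V\subset\Omega^{n-1}$ be a small, closed polydisc around the corresponding value of $(\sigma,\zeta)$. Let $\o(V)$ be its Tate algebra over a large enough finite extension of $\fr O'$. By Hensel's lemma, $B\to\o(V)$ extends to $S\to\o(V)$. We call $V$ an {\it analytic neighborhood} of $y$. For $P\in V$, the kernel of the evaluation at $P$ is a point $y(P)$ of $S$.

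This is the local description of the rigid analytic space of $S$, and it has the following standard properties; see \cite[7.1]{dj} and \cite{bgr}.
\begin{enumerate}
\item The map $P\mapsto y(P)$ is finite-to-one, $S$ is regular at every $y(P)$, and every point close enough to $y$ is of the form $y(P)$.
\item The map $S\to\o(V)$ is continuous for the supremum norm.
\item If $W\subset\spec S$ is irreducible, closed and contains $y$, then the points $y(P)\in W$ are Zariski dense in $W$.
\end{enumerate}
We also use two facts about analytic functions of one variable, both of which can be read off from the Newton polygon.
\begin{enumerate}\setcounter{enumi}{3}
\item (Schwarz) If $G$ has no zeros in the disc $|\zeta|\leq r$, then $|G(\zeta)/G(0)-1|\leq|\zeta|/r$ there.
\item (Hurwitz) If $G_i\to G\neq 0$ uniformly on a disc, then on any fixed closed subdisc, $G_i$ and $G$ have the same number of zeros for $i\gg 1$.
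\end{enumerate}
\end{say}

The second half of the next proof is a local form of the construction of completely split points in \cite{poonen}, which is also used in \cite{kol}.

\begin{lem}\label{insep.lem}
Let $A\subset A'$ be a local inclusion of complete local domains of the same dimension $d\geq 2$, with perfect residue fields $k\subset k'$. Assume that
\begin{enumerate}
\item $A'$ is normal and $\fm_AA'$ is primary to its maximal ideal, and
\item outside a proper, closed subset of $\spec A'$, points contract to points, and distinct points have distinct contractions.
\end{enumerate}
Then $A'$ is finite over $A$, and $\fr A'$ is purely inseparable over $\fr A$.
\end{lem}

Proof. Take $A_0=O[[z_1,\dots,z_{d-1}]]\subset A$ as in (\ref{noether.say}). There is a complete discrete valuation ring $O\subset O'\subset A'$ with uniformizer $t$ and residue field $k'$. By (1), $A'$ is finite over $O'[[z_1,\dots,z_{d-1}]]$. For finiteness it is thus enough to show that $k'/k$ is finite.

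If it is not, choose $\lambda_j\in k'$ that generate an infinite extension of $k$. Set $\gamma:=\sum_{j\geq 1}[\lambda_j]t^j\in O'$, where $[\lambda_j]$ is the Teichm\"uller lift, or the lift to the coefficient field. Then $\gamma$ is transcendental over $O$. Indeed, otherwise $(\fr O)(\gamma)$ would be complete, with residue field finite over $k$, and by induction it would contain every $[\lambda_j]$.

For suitable $j_l$, a point $y$ of $A'$ over $z_1=\gamma+t^{j_1}$, $z_l=t^{j_l}$ ($l\geq 2$) avoids the closed subset in (2). So $y\cap A$ is a point that does not contain $t$, and $A/(y\cap A)$ is finite over $O$. This makes $\gamma$ algebraic over $O$, a contradiction.

Next let $L$ be the separable closure of $\fr A$ in $\fr A'$, and $A_1\subset A'$ the normalization of $A$ in $L$. Choose an $O$-point $\xi_0$ of $A_0$ over which $A_1$ is \'etale, and which is not in the image of the closed subset in (2). Let $F$ be a finite, separable extension of $\fr O$ that splits the fiber over $\xi_0$.

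Since $d\geq 2$, there is a $\xi\in F^{d-1}$ arbitrarily near $\xi_0$ whose first coordinate generates $F$. By Hensel's lemma the fiber over $\xi$ is also split over $F$. So the corresponding point of $A_0$ has $[L:\fr A_0]$ preimages in $A_1$, and at least as many in $A'$. It has at most $[\fr A:\fr A_0]$ preimages in $A$. Thus (2) implies that $L=\fr A$. \qed

\end{document}
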